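\documentclass[leqno, a4paper, 12pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\bG{{\mathbb G}}
\newcommand\bP{{\mathbb P}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\cA{{\mathcal A}}
\newcommand\cB{{\mathcal B}}
\newcommand\cE{{\mathcal E}}
\newcommand\cF{{\mathcal F}}
\newcommand\cG{{\mathcal G}}
\newcommand\cJ{{\mathcal J}}
\newcommand\cK{{\mathcal K}}
\newcommand\cN{{\mathcal N}}
\newcommand\cO{{\mathcal O}}
\newcommand\cP{{\mathcal P}}
\newcommand\cX{{\mathcal X}}
\newcommand\fa{\mathfrak{a}}
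\newcommand\fc{\mathfrak{c}}
\newcommand\fr{\mathfrak{r}}
\newcommand\wG{\widehat{G}}
\newcommand\et{\text{\rm \'et}}
\newcommand\red{{\rm red}}
\newcommand\GL{{\rm GL}}
\newcommand\St{{\rm St}}

\title{Linearized vector bundles on quasi-projective schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that on every quasi-projective scheme with an action of $\bG_m$ or
$\GL_n$, every linearized coherent sheaf is a quotient of a linearized
vector bundle. The singularities are arbitrary, and no ample line bundle
is assumed to be linearizable. This answers a question of Totaro for
these groups and schemes. In particular, the quotient stack of any
quasi-projective scheme by $\GL_n$ is also the quotient of a quasi-affine
scheme by some $\GL_N$.
\end{abstract}

\section{Introduction}
\label{sec:int}

Let a connected linear algebraic group $G$ act on a quasi-projective
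scheme $X$. If $X$ is normal, then it has an ample $G$-linearized line
bundle, by a theorem of Sumihiro \cite{Sumihiro}. Thomason \cite{Thomason}
deduced that $X$ has the \emph{equivariant resolution property}: every
$G$-linearized coherent sheaf is a quotient of a $G$-linearized vector
bundle. This property allows one to do equivariant homological algebra and
$K$-theory with vector bundles. By results of Totaro \cite{Totaro} and
Gross \cite{Gross}, it holds exactly when the stack $[X/G]$ is the quotient
of a quasi-affine scheme by some $\GL_N$.

Without normality, an ample linearized line bundle may not exist; the
nodal cubic with its $\bG_m$-action has none. Brion \cite{Brion} located
the obstruction for seminormal $X$ in the group $H^1_{\et}(X,\wG)$, where
$\wG$ denotes the character group. He showed that it disappears on an
infinite \'etale cover, and obtained linear models of $X$ locally for the
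\'etale topology. There remains the global problem of whether $X$ itself
has enough linearized vector bundles. This is the quasi-projective case of
\cite[Question~3]{Totaro}. Totaro settled it for the nodal cubic
(\cite[Prop.~9.1]{Totaro}, with a correction in \cite{Rydh}).

In this article, we solve the problem in all dimensions for the groups
whose character group has rank one. Over an algebraically closed field $k$,
our result reads as follows.

\begin{theorem}\label{thm:main}
Let $X$ be a quasi-projective scheme with an action of a connected linear
algebraic group $G$. Assume that

\smallskip\noindent
{\rm (a)} one of the groups $\wG$ and $H^1_{\et}(X,\bZ)$ has rank at most
$1$, and

\smallskip\noindent
{\rm (b)} $G$ is reductive, or $X$ is seminormal, or $k$ has positive
characteristic.

\smallskip\noindent
Then every $G$-linearized coherent sheaf on $X$ is a quotient of a
$G$-linearized vector bundle.
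\end{theorem}

For $G=\GL_n$, and in particular for $G=\bG_m$, both assumptions hold for
every quasi-projective $G$-scheme, reduced or not. So the word
``quasi-affine'' may be weakened in the theorem of Totaro and Gross.

\begin{corollary}\label{cor:stack}
An algebraic stack of finite type over a field, with affine stabilizers,
has the resolution property if and only if it is isomorphic to $[X/\GL_n]$
for some $n$ and some action of $\GL_n$ on a quasi-projective scheme $X$.
\end{corollary}

For the nodal cubic, one passes to an \'etale double cover, which has
linearized line bundles of bidegree $(1,-1)$. This is special to low
dimensions. There is a projective $\bG_m$-threefold such that, on every
finite \'etale cover, every linearized line bundle is numerically trivial
(Example~\ref{ex:chain}). The local results of \cite{Brion}, and those of
Alper, Hall and Rydh \cite{AHR}, do not provide global bundles either. Thus
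new bundles of higher rank have to be constructed.

We do not treat the case where both groups in (a) have rank at least $2$,
nor that of non-reductive groups acting on non-seminormal schemes in
characteristic $0$; see Remark~\ref{rem:limits}.

Here is an outline of the proof. Section~\ref{sec:prel} builds on
\cite{Brion} to produce an ample line bundle with a \emph{twisted}
linearization. This is a linearization on an infinite cyclic cover $Y$,
which the deck transformation multiplies by a character. Sections with
bounded support then map $Y$ to an infinite chain of projective spaces.

The main construction is in Section~\ref{sec:chain}. On this chain, the
deck transformation twists $\cO(-1)$ by a character. We find a direct sum
$E$ of twisted bundles of differential forms which is twisted only by a
square root of that character. The bundle $E\otimes E^\vee$ is then
periodic, and it still has a summand of negative degree. The multiplicities
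in $E$ come from an identity between Schur functions, of the kind that
occur in the pure resolutions of Eisenbud, Fl{\o}ystad and Weyman
\cite{EFW}.

In Section~\ref{sec:appl} we prove the theorem, extend it to arbitrary
fields and group schemes, and give applications.

\medskip\noindent
{\bf Notation and conventions.}
Except in Subsection~\ref{subsec:appl}, the field $k$ is algebraically
closed, and $G$ is a smooth connected affine $k$-group. Modules over
algebraic groups are rational. For a vector space $V$ we put
$\bP(V)={\rm Proj}\,{\rm Sym}(V)$. We write $X^+$ for the seminormalization
of $X_{\red}$. An action of $G$ on $X$ lifts to $X^+$
\cite[Lem.~3.5]{Brion}. The finite universal homeomorphism $X^+\to X$
induces an equivalence of \'etale sites. For $X$ of finite type, the group
$H^1_{\et}(X,\bZ)$ is free of finite rank \cite[Thm.~7.9]{Weibel}.

\section{Preliminary results}
\label{sec:prel}

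\subsection{The resolution property}

A noetherian algebraic stack has the \emph{resolution property} if each
coherent sheaf on it is a quotient of a vector bundle. We recall two
standard facts.

\begin{lemma}\label{lem:res}
Let $f:\cX'\to\cX$ be an affine morphism of noetherian algebraic stacks.

\smallskip\noindent
{\rm (i)} If $\cX$ has the resolution property, then so does $\cX'$.

\smallskip\noindent
{\rm (ii)} The converse holds if $f$ is finite, flat and surjective.
\end{lemma}

\begin{proof}
(i) A coherent sheaf $F$ on $\cX'$ is a quotient of $f^*f_*F$, and $f_*F$ is
the union of its coherent subsheaves.

(ii) Let $F$ be coherent on $\cX$, and view
$F'=\mathcal{H}om(f_*\cO_{\cX'},F)$ as a sheaf on $\cX'$. The evaluation
$f_*F'\to F$ is onto, because $\cO_\cX\to f_*\cO_{\cX'}$ is locally split.
Finally, $f_*$ preserves surjections and vector bundles.
\end{proof}

\subsection{Twisted linearizations}
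\label{subsec:twist}

Let $X$ be a $G$-scheme of finite type and $\pi:Y\to X$ a $\bZ$-torsor. We
denote by $\tau$ the automorphism of $Y$ given by $1\in\bZ$. The action of
$G$ lifts uniquely to $Y$ and commutes with $\tau$. This is
\cite[Prop.~4.3]{Brion} for $X_{\red}$, and it passes to $X$ by invariance
of the \'etale site. For any line bundle $L$ on $X$, the automorphism
$\tau$ acts naturally on $\pi^*L$.

\begin{definition}
Let $\chi\in\wG$. A \emph{$(\pi,\chi)$-twisted linearization} of $L$ is a
$G$-linearization of $\pi^*L$ such that $\tau g\tau^{-1}=\chi(g)\,g$ on
$\pi^*L$, for all points $g$ of $G$.
\end{definition}

A twisted linearization of $L$ induces one of each power of $L$.

\begin{proposition}\label{prop:semi}
Let $X$ be a connected seminormal $G$-variety satisfying {\rm (a)}. Then
every line bundle $L$ on $X$ has a positive power which admits a twisted
linearization, for some $\pi$ and $\chi$.
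\end{proposition}

\begin{proof}
We use \cite[Prop.~2.10, Lem.~3.1, Thm.~3.3]{Brion}. After $L$ is replaced
with a power, these give a class
\[ \xi\in H^1_{\et}(X,\wG)=H^1_{\et}(X,\bZ)\otimes\wG \]
such that $L$ becomes linearizable on every equivariant \'etale cover which
kills $\xi$. If $\xi=0$, we take the trivial torsor and $\chi=1$.

Otherwise, (a) implies that $\xi=\eta\otimes\lambda$ with
$\eta\in H^1_{\et}(X,\bZ)$ primitive. Let $\pi:Y\to X$ be the torsor of
class $\eta$. Then $Y$ is connected: if a connected component has
stabilizer $e\bZ$, then $\eta$ is a multiple of $e$. Since $\pi^*\xi=0$, we
may linearize $\pi^*L$. Conjugation by $\tau$ gives a second linearization.
The ratio of the two is a unit on $G\times Y$, equal to $1$ on
$\{e_G\}\times Y$. As $Y$ is reduced and connected, this unit is a
character of $G$ by \cite[Lem.~2.6]{Brion}.
\end{proof}

\subsection{Reductive groups in characteristic zero}

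In this subsection, $k$ has characteristic $0$ and $G$ is reductive. We
remove the seminormality assumption, at the cost of changing the line
bundle.

Call a finite extension $\cA\subset\cA'$ of sheaves of algebras
\emph{elementary} if $\cA'=\cA+\fa$ for a coherent ideal $\fa$ of $\cA'$
with $\fa^2\subset\cA$. Along the zero locus of $\fa$, the map
$u\mapsto 1+u$ ($u\in\fa$) induces an isomorphism
\begin{equation}\label{eqn:units}
\cA'/\cA\;\cong\;\cA'^*/\cA^*.
\end{equation}
Both sides vanish off this locus. The isomorphism persists after any smooth
base change.

\begin{lemma}\label{lem:elem}
Let $X$ be a $G$-scheme of finite type.

\smallskip\noindent
{\rm (i)} The extension $\cO_{X_{\red}}\subset\cO_{X^+}$ is a composite of
elementary extensions given by $G$-stable ideals.

\smallskip\noindent
{\rm (ii)} A line bundle on $X$ is ample if its pull-back to $X^+$ is ample.
\end{lemma}

\begin{proof}
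(i) Put $\cB=\cO_{X^+}$, and let $\cA\neq\cB$ be a $G$-stable subalgebra
containing $\cO_{X_{\red}}$. Denote by $\fc$ the conductor of
$\cA\subset\cB$, and by $\fr$ its radical in $\cB$.

We claim that $\fr\not\subset\cA$. Otherwise $\fr=\fc$, so that
$\cA/\fc\subset\cB/\fc$ is an extension of reduced algebras. It induces a
bijection on points and isomorphisms on residue fields, and hence it is an
isomorphism at the generic points. But these are the generic points of the
support of $\cB/\cA$, a contradiction.

The extensions $\cA+\fr^{i+1}\subset\cA+\fr^i$ for $i\geq1$ are elementary,
and they connect $\cA$ to the strictly larger algebra $\cA+\fr$. We
conclude by noetherian induction.

(ii) Ampleness is insensitive to nilpotents \cite[II.4.5.14]{EGA}. So we may
consider a single elementary extension $\cA\subset\cA'=\cA+\fa$, with
corresponding morphism $X'\to X$, and a line bundle $L$ on $X$ which is
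ample on $X'$. Given a point $x$, choose $s\in H^0(X',L^n)$, $n>0$, such
that $X'_s$ is affine and contains $x$. It suffices to find a multiple $t$
of $s$ which descends to $X$ and does not vanish at $x$. Indeed, $X'_t$ is
then affine, and so is $X_t$ by Chevalley's theorem.

If $x$ is not a zero of $\fa$, we multiply $s$ by a section of some
$\fa^2\otimes L^{n'}$ which does not vanish at $x$. Suppose now that $x$ is a
zero of $\fa$. The quotient map $\partial:\cA'\to\cA'/\cA$ is a derivation
into an $\cA'/\fa$-module, and its restriction to $\fa$ is onto. Since $X'_s$
is affine, we have $s^j\partial(s)=\partial(u)$ for some $j$ and some
$u\in H^0(X',\fa\otimes L^{n(j+1)})$. Then $t=s^{j+2}-(j+2)su$ satisfies
$\partial(t)=0$ and $t(x)\neq0$.
\end{proof}

We now work on the smooth site of $\cX=[X/G]$. For a complex $\cK$ of
abelian sheaves on this site, the group $G(k)$ acts on $H^i(X,\cK)$. It
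fixes the image of $H^i(\cX,\cK)$.

\begin{lemma}\label{lem:inj}
Suppose that $\cK$ is obtained from shifts of coherent sheaves by finitely
many extensions, as a complex of abelian sheaves. Then the maps
$H^i(\cX,\cK)\to H^i(X,\cK)$ are injective.
\end{lemma}

\begin{proof}
These groups are $\bQ$-vector spaces. Let $\Sigma\subset\bQ[G(k)]$ be the
multiplicative set of elements with augmentation $1$. We prove the
assertion together with the following one:

\smallskip\noindent
$(*)$ for each $w\in H^i(X,\cK)$ there is $e\in\Sigma$ such that $ew$ comes
from $H^i(\cX,\cK)$.

\smallskip
First let $\cK$ be coherent. Then $H^i(X,\cK)$ is a $G$-module, with
invariants $H^i(\cX,\cK)$. The simple $G$-modules are defined over $\bQ$ for
the split $\bQ$-form of $G$, and $G(\bQ)$ is Zariski dense. So the density
theorem gives an element of $\bQ[G(\bQ)]$ which acts as $1$ on the trivial
module, and as $0$ on any given finite set of nontrivial simple modules.
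This proves $(*)$.

Next, consider a triangle $\cK'\to\cK\to\cK''$ with connecting map $\delta$,
where both assertions hold for $\cK'$ and $\cK''$.

Let $u\in H^i(\cX,\cK)$ vanish on $X$. Its image in $H^i(\cX,\cK'')$ is zero,
so $u$ comes from some $u'\in H^i(\cX,\cK')$, and $u'|_X=\delta w''$ for some
$w''\in H^{i-1}(X,\cK'')$. Choose $e\in\Sigma$ and $u''$ with $ew''=u''|_X$.
Since $e$ fixes $u'|_X$, the class $u'-\delta u''$ vanishes on $X$. Hence
$u'=\delta u''$ and $u=0$.

Finally, let $w\in H^i(X,\cK)$. For some $e_1\in\Sigma$, the image of $e_1w$
in $H^i(X,\cK'')$ comes from a class $u''$ on $\cX$. We have $\delta u''=0$,
since this holds on $X$. So $u''$ lifts to some $u\in H^i(\cX,\cK)$, and
$e_1w-u|_X$ comes from $H^i(X,\cK')$. Applying $(*)$ for $\cK'$ gives
$e_2\in\Sigma$ such that $e_2e_1w$ comes from $\cX$.
\end{proof}

\begin{proposition}\label{prop:red}
Let $X$ be a connected quasi-projective $G$-scheme satisfying {\rm (a)}.
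Then some ample line bundle on $X$ admits a twisted linearization.
\end{proposition}

\begin{proof}
Denote by $f:X^+\to X$ the natural map. By Proposition~\ref{prop:semi},
there are an ample line bundle $L$ on $X$, a $\bZ$-torsor $\pi:Y\to X$ and a
character $\chi$, such that $f^*L$ has a linearization twisted by $\chi$ and
the pull-back of $\pi$.

To a morphism $U\to\cX$, associate the groupoid $\cG(U)$ of line bundles on
the $G$-scheme $U\times_\cX X$ with such a twisted linearization. Two objects
differ by a linearized line bundle, that is, by a line bundle on $U$.
Objects exist locally, since the pull-back of $Y$ is locally
$G\times U\times\bZ$. Thus $\cG$ is a $\bG_m$-gerbe on $\cX$. Its pull-back to
$X$ is trivial, and $\cG(X)$ is identified with the groupoid of line bundles
on $X$, by restriction to the diagonal section of $X\times_\cX X\to X$.

Let $\cK$ be the complex $\bG_m\to f_*\bG_m$ in degrees $0$ and $1$. As $f$ is
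finite, it has no higher direct images in the \'etale topology. So the
obstruction to lifting our object of $\cG([X^+/G])$ to $\cG(\cX)$ is a class
$o\in H^2(\cX,\cK)$. It vanishes on $X$, because $f^*L$ lifts to $L$.

The cohomology sheaves of $\cK$ are $1+\cN$, where $\cN$ is the nilradical,
and $\cO_{X^+}^*/\cO_{X_{\red}}^*$. The first is filtered by the sheaves
$\cN^i/\cN^{i+1}$. The second is filtered by coherent sheaves too, by
Lemma~\ref{lem:elem}~(i) and (\ref{eqn:units}). Hence $o=0$ by
Lemma~\ref{lem:inj}. We obtain a line bundle $L'$ with a twisted
linearization such that $f^*L'\cong f^*L$. It is ample by
Lemma~\ref{lem:elem}~(ii).
\end{proof}

\section{Periodic vector bundles on chains of projective spaces}
\label{sec:chain}

\subsection{The chain}

Let $W$ be a vector space of dimension $d\geq1$. Put $H=\GL(W)\times\bG_m$,
and let $\omega:H\to\bG_m$ be the second projection. For $n\in\bZ$, consider
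the $H$-module $W_n=W\otimes\omega^{2n}$. We define
\[ \cP={\rm Proj}\Big({\rm Sym}\big(\textstyle\bigoplus_{n\in\bZ}W_n\big)
\big/\big(W_mW_n \;:\; |m-n|\geq2\big)\Big). \]
This is the union of the projective spaces $P_n=\bP(W_n\oplus W_{n+1})$. The
scheme-theoretic intersection of $P_{n-1}$ and $P_n$ is $\bP(W_n)$, and
non-consecutive spaces are disjoint. The identity maps $W_n\to W_{n+1}$
define an automorphism $\sigma$ of $\cP$. It commutes with the action of $H$
on $\cP$, but not with that on $\cO(1)$.

\begin{theorem}\label{thm:chain}
There is an $H\times\langle\sigma\rangle$-linearized vector bundle $\cE$ on
$\cP$ with an $H$-equivariant surjection
$\cE|_{\bP(W_0)}\to\cO_{\bP(W_0)}(-1)$.
\end{theorem}

\begin{example}\label{ex:chain}
The quotient $X=\cP/\langle\sigma\rangle$ is obtained from $\bP^{2d-1}$ by
identifying two disjoint linear subspaces of dimension $d-1$. It is a
projective $\bG_m$-variety; for $d=1$ it is the nodal cubic.

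Let $d\geq2$. The connected finite \'etale covers of $X$ are the varieties
$\cP/\langle\sigma^\ell\rangle$. Take a linearized line bundle on one of
them. It has the same degree $m$ on all the $P_n$, because $\bP(W_n)$
contains a line. The weights of $\bG_m$ on its fibers over $\bP(W_n)$ and
$\bP(W_{n+1})$ differ by $2m$. Periodicity forces $m=0$. So the bundle $\cE$
cannot be built from linearized line bundles on such covers.
\end{example}

\subsection{An identity of characters}

For variables $z=(z_1,\ldots,z_N)$ and an integer $i$, put
\[ D_i(z)=(-1)^i\sum_{j=1}^N
\frac{z_j^{\,2N-2i-3}}{\prod_{l\neq j}(z_j^2-z_l^2)},
\qquad c_i(z)=D_i(z)\prod_{j<l}(z_j+z_l). \]
We write $\rho=(N-1,\ldots,1,0)$ and $a_\nu(z)=\det(z_j^{\nu_l})$. The
irreducible characters of $\GL_N(\mathbb C)$ are the functions
$s_\lambda=a_{\lambda+\rho}/a_\rho$, where $\lambda\in\bZ^N$ is weakly
decreasing.

\begin{lemma}\label{lem:D}
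{\rm (i)} $D_i$ is symmetric and homogeneous of degree $-2i-1$.

\smallskip\noindent
{\rm (ii)} $D_i(z_1,\ldots,z_N)+z_N^2D_{i+1}(z_1,\ldots,z_N)
=D_i(z_1,\ldots,z_{N-1})$ if $N\geq2$.

\smallskip\noindent
{\rm (iii)} For $0\leq i\leq N-1$, the function $c_i$ is an irreducible
character of $\GL_N(\mathbb C)$.
\end{lemma}

\begin{proof}
(i) is clear. In the left-hand side of (ii), the $j$th numerator is
$z_j^{2N-2i-5}(z_j^2-z_N^2)$, which gives the formula.

(iii) Let $\nu=(2N-2i-3,\,2N-4,\,2N-6,\ldots,2,0)$. Expanding the determinant
along the line of the first exponent gives
\[ a_\nu(z)=(-1)^iD_i(z)\prod_{j<l}(z_j^2-z_l^2). \]
Thus $c_i=(-1)^ia_\nu/a_\rho$. The entries of $\nu$ are distinct, since only
the first one is odd, and exactly $i$ of them exceed the first one. So the
sign $(-1)^i$ is that of the permutation which sorts $\nu$.
\end{proof}

\begin{proposition}\label{prop:mult}
There exist nonzero finite-dimensional $H$-modules $C_0,\ldots,C_{2d-1}$ such
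that, for $0\leq a\leq d-1$, the $H$-modules
\[ A_a=\bigoplus_{b=0}^d C_{a+b}\otimes\Lambda^bW\otimes\omega^{2b},
\qquad
B_a=\bigoplus_{b=0}^d C_{a+b}\otimes\Lambda^bW\otimes\omega^{2a} \]
satisfy $A_a\cong B_a\otimes\omega$.
\end{proposition}

\begin{proof}
Let $y=(y_1,\ldots,y_d)$, and let
$R=\bZ[y^{\pm1}]^{\mathfrak S_d}[\omega^{\pm1}]$ be the character ring of
$H$. An element of $R$ is called \emph{effective} if its coordinates in the
basis $s_\lambda(y)\,\omega^m$ are nonnegative. Equivalently, it is the
character of a representation of
$\GL_d(\mathbb C)\times\mathbb C^*$. We denote by $e_b$ the elementary
symmetric functions, and we put $y^2=(y_1^2,\ldots,y_d^2)$.

\smallskip\noindent
\emph{Step 1: the identity with $y^2$ in place of $y$.}
Take $N=2d$ and $z=(y,\omega y)$. We apply Lemma~\ref{lem:D}~(ii) $d$ times,
removing either the variables $\omega y$ or the variables $y$. This gives
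\begin{align*}
\sum_b e_b(y^2)\,\omega^{2b}\,D_{a+b}(y,\omega y)&=D_a(y),\\
\sum_b e_b(y^2)\,D_{a+b}(y,\omega y)&=D_a(\omega y)=\omega^{-2a-1}D_a(y).
\end{align*}
For $0\leq i\leq 2d-1$, put $\gamma_i=c_i(y,\omega y)$. By
Lemma~\ref{lem:D}~(iii), this is a nonzero effective element of $R$.
Multiplying both equations by $\prod_{j<l}(z_j+z_l)$, we obtain
\begin{equation}\label{eqn:square}
\sum_b e_b(y^2)\,\omega^{2b}\,\gamma_{a+b}
=\omega^{2a+1}\sum_b e_b(y^2)\,\gamma_{a+b}
\qquad(0\leq a\leq d-1).
\end{equation}

\smallskip\noindent
\emph{Step 2: halving the exponents.}
From now on, $\rho=(d-1,\ldots,0)$. Define a $\bZ[\omega^{\pm1}]$-linear map
$\Phi:R\to R$ by
\[ \Phi(s_\lambda)=
\begin{cases}
s_\mu&\text{if }\lambda+\rho=2(\mu+\rho)\text{ for some }\mu\in\bZ^d,\\
0&\text{otherwise.}
\end{cases} \]
It preserves effective elements, and $\Phi(s_\rho)=1$. For $h\in R$, the
polynomial $a_\rho\Phi(h)$ is obtained from $a_\rho h$ by keeping the
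monomials whose exponents in $y$ are all even, and halving these exponents.
It follows that
\[ \Phi\big(e_b(y^2)\,h\big)=e_b(y)\,\Phi(h). \]

Put $g=s_\rho(y)\sum_i\gamma_i(y^{-1},\omega^{-1})$ and
$\gamma_i'=\Phi(g\gamma_i)$. The product of a nonzero character with its dual
contains the trivial character. Hence $g\gamma_i$ is effective and contains
$s_\rho$, so that $\gamma'_i$ is effective and nonzero. We multiply
(\ref{eqn:square}) by $g$ and apply $\Phi$:
\begin{equation}\label{eqn:char}
\sum_b e_b(y)\,\omega^{2b}\,\gamma'_{a+b}
=\omega^{2a+1}\sum_b e_b(y)\,\gamma'_{a+b}.
\end{equation}

\smallskip\noindent
\emph{Step 3: from characters to modules.}
Let $C_i$ be a direct sum of Weyl modules of $H$ with character $\gamma'_i$.
By (\ref{eqn:char}), the modules $A_a$ and $B_a\otimes\omega$ have the same
character. In characteristic $0$, they are therefore isomorphic.

In characteristic $p$, let $\St$ be the Steinberg module of $\GL(W)$ with
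highest weight $(p^r-1)\rho$. Given a finite-dimensional $H$-module $A$, the
weight $(p^r-1)\rho+\mu$ is dominant for every weight $\mu$ of $A$, if $r$ is
large. The tensor identity and Kempf's vanishing theorem then show that
$\St\otimes A$ has a good filtration. The same holds for its dual, since
$\St$ is self-dual up to a character. So $\St\otimes A$ is a tilting module
for $r\gg0$. Tilting modules are determined by their characters (see
\cite{Donkin} or \cite[Ch.~II.E]{Jantzen}). Thus it suffices to replace every
$C_i$ with $\St\otimes C_i$, for one large $r$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:chain}}

On $P_0=\bP(W_0\oplus W_1)$, let $K$ be the kernel of the evaluation map
$(W_0\oplus W_1)\otimes\cO\to\cO(1)$. Define $K_W$ on $\bP(W)$ in the same
way; it has rank $d-1$. We identify both $\bP(W_0)$ and $\bP(W_1)$ with
$\bP(W)$, compatibly with $\sigma$. Then we have isomorphisms of
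$H$-linearized bundles
\[ K|_{\bP(W_0)}\cong K_W\oplus(W\otimes\omega^2),\qquad
K|_{\bP(W_1)}\cong(K_W\otimes\omega^2)\oplus W. \]
With the modules of Proposition~\ref{prop:mult}, put
\[ E=\bigoplus_{i=0}^{2d-1}\Lambda^iK\otimes C_i. \]
Expanding the exterior powers of the above direct sums gives
\[ E|_{\bP(W_0)}\cong\bigoplus_{a=0}^{d-1}\Lambda^aK_W\otimes A_a,\qquad
E|_{\bP(W_1)}\cong\bigoplus_{a=0}^{d-1}\Lambda^aK_W\otimes B_a. \]
So these two restrictions differ by the character $\omega$. Therefore the
two restrictions of $E\otimes E^\vee$ are isomorphic as $H$-linearized
bundles.

Fix such an isomorphism. Transport $E\otimes E^\vee$ to each $P_n$ by
$\sigma^n$, and glue consecutive copies along $\bP(W_n)$ by the translates of
this isomorphism. By Milnor patching \cite[\S2]{Milnor}, we obtain a vector
bundle $\cE_0$ on $\cP$. It carries commuting actions of $H$ and $\sigma$.

The restriction of $\cE_0$ to $\bP(W_0)$ has the direct summand
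\[ \Lambda^{d-1}K_W\otimes A_{d-1}\otimes A_0^\vee\cong\cO(-1)\otimes Q,
\qquad Q=\det(W)\otimes A_{d-1}\otimes A_0^\vee. \]
The module $Q$ is nonzero, since the $C_i$ are nonzero. The bundle
$\cE=\cE_0\otimes Q^\vee$, where $\sigma$ acts trivially on $Q^\vee$, has the
required property. \qed

\section{Proof of the main result, and applications}
\label{sec:appl}

\subsection{From twisted linearizations to resolutions}

\begin{theorem}\label{thm:twist}
Let $X$ be a $G$-scheme of finite type. If some ample line bundle $L$ on $X$
admits a twisted linearization, then $[X/G]$ has the resolution property.
\end{theorem}

\begin{proof}
Let $\pi:Y\to X$, $\tau$ and $\chi$ be as in Subsection~\ref{subsec:twist},
and put $M=\pi^*L$. Let $F$ be a $G$-linearized coherent sheaf on $X$. We
may assume that $X$ is nonempty.

\smallskip\noindent
\emph{Step 1: sections with bounded support.}
By \cite[Prop.~4.3]{Brion}, applied to $X_{\red}$, there is a closed
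$G$-stable subvariety $Z_0\subset Y$ with the following properties. It is
finite and surjective over $X$, its translates $\tau^iZ_0$ cover $Y$, and it
meets only finitely many of them. Since $Y$ is locally noetherian, these
translates form a locally finite family. So the union $Z$ of those which
meet $Z_0$ is a closed neighborhood of $Z_0$, finite over $X$. Choose
$c\geq1$ such that $Z\cap\tau^iZ=\emptyset$ whenever $|i|\geq c$.

Let $\cJ\subset\cO_Y$ be the ideal of sections supported in $Z$. It is
coherent and $G$-stable, and it equals $\cO_Y$ near $Z_0$. Its annihilator
defines a $G$-stable closed subscheme $Z'\subset Y$, supported in $Z$ and
hence finite over $X$. In particular, $M|_{Z'}$ is ample.

Both $\cJ$ and $\cF=\cJ\cdot\pi^*F$ are coherent sheaves on $Z'$. After
replacing $L$ with a power, we may therefore choose finite-dimensional
$G$-submodules
\[ V\subset H^0(Y,\cJ\otimes M),\qquad V'\subset H^0(Y,\cF\otimes M) \]
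which generate these two sheaves. The second one gives an equivariant
surjection
\begin{equation}\label{eqn:surj}
V'\otimes M^{-1}|_{Z'}\longrightarrow\cF.
\end{equation}

\smallskip\noindent
\emph{Step 2: a morphism to the chain.}
Put $\sigma=\tau^{2c}$ and
\[ W=\bigoplus_{-c<i\leq c}\tau^iV,\qquad W_n=\sigma^nW. \]
These are external direct sums, with natural $G$-linear maps to $H^0(Y,M)$.
By the definition of a twisted linearization, $\sigma^n$ identifies $W_n$
with $W\otimes\omega^{2n}$, where $\omega$ is one of the characters
$\chi^{\pm c}$. The module $W$ and the character $\omega$ define a
homomorphism $G\to H=\GL(W)\times\bG_m$.

The sections in the $W_n$ generate $M$, since $V$ does so along $Z_0$. If
$|m-n|\geq2$, then the sections in $W_m$ and in $W_n$ have disjoint supports,
and so their products vanish. We thus obtain a
$G\times\langle\sigma\rangle$-equivariant morphism
\[ \varphi:Y\longrightarrow\cP, \]
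with $\varphi^*\cO(1)\cong M$ as $G$-linearized line bundles. For $n\neq0$,
the sections in $W_n$ vanish on a neighborhood of $Z$. Hence
$\varphi|_{Z'}$ factors through $\bP(W_0)$.

\smallskip\noindent
\emph{Step 3: descent.}
Let $X'=Y/\langle\sigma\rangle$, and let $q:X'\to X$ be the induced finite
\'etale cover. Take $\cE$ as in Theorem~\ref{thm:chain}. Then $\varphi^*\cE$
descends to a $G$-linearized vector bundle $E'$ on $X'$.

The subscheme $Z'$ is disjoint from its translates $\sigma^nZ'$, $n\neq0$.
So the finite morphism $Z'\to X'$ is a monomorphism, and hence a closed
immersion. Likewise, the subsheaf $\bigoplus_n\sigma^n\cF$ of $\pi^*F$
descends to a subsheaf $\cF'\subset q^*F$. This subsheaf is the direct image
of $\cF$ under $Z'\to X'$, and it equals $q^*F$ near the image of $Z_0$.

By Step 2, we have an equivariant surjection $E'|_{Z'}\to M^{-1}|_{Z'}$.
Together with (\ref{eqn:surj}), it gives an equivariant surjection
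$V'\otimes E'\to\cF'$. Now consider the composition
\[ q_*(V'\otimes E')\longrightarrow q_*\cF'\subset q_*q^*F
\xrightarrow{\ \rm trace\ }F. \]
Its source is a $G$-linearized vector bundle, and the first map is onto.
\'Etale locally on $X$, the sheaf $q_*q^*F$ is the sum of one copy of $F$ for
each sheet of $q$, and the trace is the sum map. Since $Z_0\to X$ is
surjective, $q_*\cF'$ contains one of these copies near any given point. So
the composition is onto.
\end{proof}

\noindent
{\sc Proof of Theorem \ref{thm:main}.}
Since $G$ is connected, we may assume that $X$ is connected. If $X$ is
seminormal, we combine Proposition~\ref{prop:semi} with
Theorem~\ref{thm:twist}. If $k$ has characteristic $0$ and $G$ is reductive,
we use Proposition~\ref{prop:red} instead.

It remains to treat an arbitrary $X$ in characteristic $p$. We use the
Frobenius morphism, as in \cite[Sec.~4.3]{Brion}. For $m\gg0$, the $p^m$th
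power map sends $\cO_{X^+}$ into $\cO_{X_{\red}}$ \cite[Lem.~4.10]{Brion},
and the $p^m$th power map of $\cO_X$ factors through $\cO_{X_{\red}}$.
Composing these gives an affine $k$-morphism
\[ X\longrightarrow X_1=(X^+)^{(p^{2m})}. \]
The construction commutes with pull-back under the action and the projection
$G\times X\to X$. So this morphism is equivariant, where $G$ acts on $X_1$
through its Frobenius homomorphism.

As an abstract scheme, $X_1$ is isomorphic to $X^+$. It is thus a seminormal
quasi-projective $G$-variety satisfying (a). We conclude by the seminormal
case and Lemma~\ref{lem:res}~(i). \qed

\subsection{Arbitrary fields, stacks and fiber bundles}
\label{subsec:appl}

We now let $k$ be any field, with algebraic closure $\bar k$.

\begin{theorem}\label{thm:field}
Let $G$ be an affine group scheme of finite type over $k$, acting on a
quasi-projective scheme $X$. Assume that $X_{\bar k}$ and
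$G'=(G_{\bar k})^0_{\red}$ satisfy {\rm (a)} and {\rm (b)}. Then $[X/G]$ has
the resolution property.
\end{theorem}

\begin{proof}
The morphism $[X_{\bar k}/G']\to[X_{\bar k}/G_{\bar k}]$ is finite, flat and
surjective. By Theorem~\ref{thm:main} and Lemma~\ref{lem:res}~(ii), its
target has the resolution property.

Let $F$ be a coherent sheaf on $[X/G]$. Then $F_{k'}$ is a quotient of a
vector bundle for some finite extension $k'/k$. Taking the direct image to
$[X/G]$, we find that $F^{\oplus[k':k]}$ is a quotient of a vector bundle,
and hence so is $F$.
\end{proof}

\noindent
{\sc Proof of Corollary \ref{cor:stack}.}
A stack with affine stabilizers and the resolution property is of the form
$[U/\GL_n]$ with $U$ quasi-affine \cite[Thm.~1.1]{Gross}. Here $U$ is of
finite type, and so it is quasi-projective. The converse is
Theorem~\ref{thm:field} for $\GL_n$. \qed

\begin{corollary}\label{cor:appl}
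Let $X$ and $G$ be as in Theorem~\ref{thm:field}.

\smallskip\noindent
{\rm (i)} Every $G$-linearized coherent sheaf of finite Tor-dimension on $X$
has a finite resolution by $G$-linearized vector bundles.

\smallskip\noindent
{\rm (ii)} Some $G$-linearized vector bundle on $X$ has a quasi-affine frame
bundle.

\smallskip\noindent
{\rm (iii)} Let $S$ be a scheme of finite type with the resolution property,
and $P\to S$ a $G$-torsor. Then the associated fiber bundle $P\times^GX$ has
the resolution property.
\end{corollary}

\begin{proof}
(i) Resolve the sheaf by linearized vector bundles. A high enough syzygy is
locally free.

(ii) By \cite[Thm.~1.1]{Gross}, there is a vector bundle $E$ on $[X/G]$ whose
frame bundle is a quasi-affine scheme. The frame bundle of the pull-back of
$E$ to $X$ is a $G$-torsor over that scheme, and hence is quasi-affine.

(iii) By \cite[Thm.~1.1]{Gross} again, $S\times[X/G]$ is the quotient of a
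quasi-affine scheme by a product of two general linear groups. So it has the
resolution property \cite{Thomason}. The morphism
$P\times^GX\to S\times[X/G]$ is a base change of the diagonal of $BG$, and is
therefore affine. Now apply Lemma~\ref{lem:res}~(i).
\end{proof}

\begin{remark}\label{rem:limits}
Assumption (a) is used only to write the obstruction class
$\xi\in H^1_{\et}(X,\bZ)\otimes\wG$ as a decomposable tensor. For a general
class, the chain $\cP$ would be replaced with a configuration of projective
spaces indexed by a periodic triangulation of $\mathbb R^r$, $r\geq2$.
Lemma~\ref{lem:D} still provides multiplicities that match along the faces.
But the gluing isomorphisms must then satisfy cocycle conditions, which are
empty for a chain, and we do not know how to meet them. So the question
remains open here for tori of rank at least $2$.

Assumption (b) cannot be removed by our method either. In characteristic $0$,
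no ample line bundle on the cuspidal cubic becomes $\bG_a$-linearizable on an
\'etale $\bZ$-cover: such covers are trivial, and one applies
\cite[Ex.~2.16]{Brion}. We know no counterexample to Theorem~\ref{thm:main}
with (a) or (b) omitted.
\end{remark}

\end{document}
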